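\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dim}{Dim}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
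\newcommand{\norm}[1]{\left\| #1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}

\title[Density of states on the hyperbolic plane]{Continuity of the density of states on the hyperbolic plane and eigenvalue multiplicities of large surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger operators $-\Delta + V$ on the hyperbolic plane, where $V$ is a bounded random potential whose law is invariant under isometries.
We prove that the density of states of every such operator is continuous.
No independence, regularity, or smallness is required of $V$.
It follows that on closed surfaces of genus $g$ with pinched negative curvature and injectivity radius tending to infinity, all Laplace eigenvalues in a fixed bounded interval have multiplicity $o(g)$.
We also show that in a constant magnetic field $b$, the largest possible atom of the density of states is exactly $(2|b|-1)_+/4\pi$.
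The proofs use exponential weights built from a Gaussian analytic function.
\end{abstract}

\maketitle

\section{Introduction}

A random potential $V$ on a homogeneous space is called {\em stationary} if its law does not change when $V$ is composed with a motion of the space.
The {\em density of states} of $H = -\Delta + V$ is the measure $\nu$ that assigns to an interval $I$ the expected trace, per unit volume, of the spectral projection $\one_I(H)$.
The density of states is {\em continuous} if $\nu$ has no atoms.
An atom at $E$ means that the square-integrable solutions to $Hu = Eu$ have positive dimension per unit volume.

On the lattice $\Z^n$, continuity was proved by Craig and Simon \cite{CS83}, and a short proof was then given by Delyon and Souillard \cite{DS84}.
The corresponding question on $\R^n$ appears in Simon's list of open problems \cite{Sim00}.
Bourgain and Klein \cite{BK13} answered it for bounded potentials and $n \le 3$, using the quantitative unique continuation estimates of Bourgain and Kenig \cite{BK05}.
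For random models on amenable covering manifolds, see \cite{LPPV08}.

This article concerns the same question on the hyperbolic plane, where the density of states was studied by Sznitman \cite{Szn89}.
The proofs in \cite{CS83}, \cite{DS84}, and \cite{BK13} all use that the boundary of a large box is negligible in comparison with its volume.
No such sets exist in the hyperbolic plane, and without them the conclusion may fail.
The adjacency operator of a biregular tree with two different degrees has an eigenvalue, see \cite{Aom91}.
Periodic operators on covering manifolds can have eigenvalues \cite{KOS89}.
On the hyperbolic plane itself, a constant magnetic field of strength greater than $1/2$ produces Landau levels \cite{CH85}.
As far as we know, it has remained open whether a bounded stationary potential alone can produce an atom.
Theorem \ref{DOS} shows that it cannot, and Theorem \ref{magnetic} gives the sharp bound for an atom in every constant magnetic field.

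The finite-volume form of the question asks how degenerate the spectrum of a closed surface of large genus $g$ can be.
By a theorem of Besson \cite{Bes80}, the $k$-th eigenvalue has multiplicity at most $4g + 2k + 1$.
For surfaces with pinched negative curvature and injectivity radius bounded below, Letrouit and Machado \cite{LM24} obtained the sublinear bound $O(g/\log\log g)$ for each fixed $k$.
Their heat kernel argument applies at the bottom of the spectrum.
In the bulk, where $k$ is comparable to $g$, the bound $o(g)$ is known for the Laplacian on surfaces of {\em constant} curvature whose injectivity radius is bounded below and is large at most points \cite{DW78}, \cite{ABB17}, and \cite{Mon22} gives a rate for random hyperbolic surfaces.
Those results rely on the explicit Plancherel measure of the hyperbolic plane.
For variable curvature, or with a general potential, we are not aware of a bound in the bulk that is better than $O(g)$.
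Theorems \ref{clusterI} and \ref{clusterII} give the bound $o(g)$ in both cases, under the same hypothesis on the injectivity radius.

The proof has three steps.
First, the dimension per unit area of an eigenspace is at most that of a space of solutions that are square-integrable against $e^{-2\tau\phi}$, where $\phi$ is a random harmonic function with stationary gradient and $\tau$ is arbitrary.
Second, as $\tau \to \infty$, the potential drops out.
What remains of a solution is a pair consisting of a holomorphic and an antiholomorphic differential, subject to one linear condition at each saddle point of $\phi$.
Third, we count.
The pairs have dimension $\frac 1{2\pi}$ per unit area, the saddle points have density $\frac 1 {2\pi}$, and after averaging in $\tau$, the conditions are independent enough to leave nothing.

Several ingredients come from other problems.
Large exponential weights were used by Thomas \cite{Tho73} to exclude eigenvalues of periodic operators in Euclidean space.
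Holomorphic phases with non-degenerate critical points were introduced in inverse problems by Bukhgeim \cite{Buk08}, and were used on Riemann surfaces by Guillarmou and Tzou \cite{GT11}.
Our notion of dimension is a version of the von Neumann dimension in \cite{Ati76}, and the first step is related to the twisting of $L^2$-Betti numbers in \cite{Luc18}.
The count uses the mass transport principle in the form given by Benjamini and Schramm \cite{BS01}.
Invariant labelings were used to bound spectral atoms of random graphs in \cite{BSV17}.

Throughout, $\D$ is the unit disc, $\T$ is the unit circle, $B_r = \set{|z| < r}$, and $m$ is Lebesgue measure.
We write $\partial = \frac 1 2 (\partial_x - i \partial_y)$, $\bar\partial = \frac 1 2 (\partial_x + i \partial_y)$, and $t_+ = \max\set{t, 0}$.
The value of a constant $C$ may differ between occurrences.

Section \ref{S:Statements} contains the definitions and the statements of our four theorems.
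Section \ref{S:Weighted} is deterministic and describes weighted solutions as $\tau \to \infty$.
In Section \ref{S:Stationary}, we introduce the random weight and carry out the dimension count.
These results are combined in Section \ref{S:Proofs} to prove the theorems.

\section{Theorem Statements}
\label{S:Statements}

We model the hyperbolic plane by $\D$ with the metric $\rho^2 |dz|^2$, where $\rho(z) = 2/(1 - |z|^2)$.
The area measure is $d\mu = \rho^2 dm$, and $G$ is the group of orientation-preserving isometries.
For $b \in \R$, set
$$\sigma = - b \log(1 - |z|^2), \qquad D_+ = e^{\sigma} \partial \, e^{-\sigma}, \qquad D_- = e^{-\sigma} \bar\partial \, e^{\sigma}.$$
Since $[D_+, D_-] = 2 \partial \bar \partial \sigma = \frac 1 2 b \rho^2$, the Laplacian with constant magnetic field $b$ can be written as
\begin{equation}
\label{HbDefn}
H_b := -2 \rho^{-2} (D_+ D_- + D_- D_+) = -4 \rho^{-2} D_+ D_- + b = -4 \rho^{-2} D_- D_+ - b.
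\end{equation}
We take its self-adjoint realization in $L^2(\mu)$.
In particular, $H_0 = -\Delta$.

Let $\cV_M$ be the set of real-valued $V \in L^\infty(\D)$ with $\norm{V}_{L^\infty} \le M$.
In the weak-$*$ topology, $\cV_M$ is compact and metrizable.
A {\em bounded stationary potential} is a random element $V$ of some $\cV_M$ such that $V \circ \gamma$ has the same law as $V$ for every $\gamma \in G$.
The density of states of $H_b + V$ is
\begin{equation}
\label{nuDefn}
\nu(I) := \frac{1}{\mu(B_r)} \, \E \tr\left[ \one_{B_r} \one_I(H_b + V) \one_{B_r} \right].
\end{equation}
By stationarity, it does not depend on $r \in (0,1)$.

Our main result is the hyperbolic counterpart of the continuity theorem in \cite{BK13}.

\begin{theorem}[Continuity of the density of states]
\label{DOS}
Let $V$ be a bounded stationary potential on the hyperbolic plane.
Then the density of states $\nu$ of $-\Delta + V$ has no atoms.
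Moreover, for all $M, \delta > 0$, there exists $\eps(M, \delta) > 0$ so that if $E \in \R$ and $\norm{V - E}_{L^\infty} \le M$ almost surely, then
$$\nu([E - \eps, E + \eps]) \le \delta.$$
\end{theorem}

\begin{remark}
It follows that any given $E$ is almost surely not an eigenvalue.
The theorem applies to bounded potentials built from a Poisson process or from any other invariant point process.
It also applies to alloy-type potentials over a cocompact lattice $\Gamma \subset G$, with compactly supported bounded single-site profile and arbitrary bounded $\Gamma$-stationary couplings.
These become stationary after composition with a uniformly distributed element of $\Gamma \backslash G$.
\end{remark}

The next two theorems concern closed, connected, oriented surfaces.
We write $\inj(x)$ for the injectivity radius at a point $x$, and we consider surfaces $X$ for which
\begin{equation}
\label{injCond}
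\inf_{x \in X} \inj(x) \ge \iota \qquad \text{and} \qquad \area\set{x \in X : \inj(x) < R} \le \eps \area(X).
\end{equation}
Eigenvalues are always counted with multiplicity.
When $V$ is constant, the following result is a consequence of the limit multiplicity theorem in \cite{ABB17}.

\begin{theorem}[Eigenvalue clusters I]
\label{clusterI}
For all $M, \iota, \delta > 0$, there exist $\eps, R > 0$ with the following property.
Let $X$ be a closed hyperbolic surface of genus $g$ that satisfies \eqref{injCond}, and let $V$ be real-valued with $\norm{V}_{L^\infty(X)} \le M$.
Then $-\Delta_X + V$ has at most $\delta g$ eigenvalues in $[-\eps, \eps]$.
\end{theorem}

Because the potential is arbitrary, we may pass to variable curvature.
The curvature hypothesis below is the one in \cite{LM24}.
We assume more about the injectivity radius, and we reach every eigenvalue in a bounded interval.

\begin{theorem}[Eigenvalue clusters II]
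\label{clusterII}
For all $A \ge 1$ and $\Lambda, \iota, \delta > 0$, there exist $\eps, R > 0$ with the following property.
Let $X$ be a smooth closed Riemannian surface of genus $g$ that satisfies \eqref{injCond} and whose Gauss curvature takes values in $[-A, -A^{-1}]$.
Then for every $\lambda \in [0, \Lambda]$, the operator $-\Delta_X$ has at most $\delta g$ eigenvalues in $[\lambda - \eps, \lambda + \eps]$.
\end{theorem}

\begin{remark}
Our proofs use compactness, so they give no explicit values for $\eps$ and $R$ in Theorems \ref{DOS}--\ref{clusterII}.
We do not know whether the second condition in \eqref{injCond} can be removed.
\end{remark}

The last theorem allows a magnetic field, and the other three will be derived from it.
It shows that no bounded stationary potential creates an atom larger than the lowest Landau level.

\begin{theorem}[Sharp bound for atoms]
\label{magnetic}
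Let $b \in \R$ and let $V$ be a bounded stationary potential.
For every $E \in \R$, the density of states of $H_b + V$ satisfies
\begin{equation}
\label{atomBound}
\nu(\set{E}) \le \frac{(2|b| - 1)_+}{4\pi}.
\end{equation}
Equality holds when $V = 0$ and $E = |b|$.
In particular, the density of states is continuous for all bounded stationary potentials if and only if $|b| \le \frac 1 2$.
\end{theorem}

\section{Solutions with harmonic weights}
\label{S:Weighted}

Throughout this section, $M > 0$, $b \in \R$, and $r \in (0,1)$ are fixed.
We first define a quantity that measures how large a solution of unit weighted norm can be at the origin.
We then bound it uniformly over harmonic weights, identify the limits of weighted solutions, and average over the large parameter.

For $u \in C^1$, let
$$Ju = (J_1 u, J_2 u, J_3 u) := \left(u, \ \rho^{-1} D_+ u, \ \rho^{-1} D_- u\right).$$
Given a continuous function $w : \D \to \R$, let $\cS_r(w)$ be the set of all $u \in W^{2,2}_{\mathrm{loc}}(B_r)$ such that
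\begin{equation}
\label{SDefn}
|H_b u| \le M |u| \ \text{ a.e. in } B_r \qquad \text{and} \qquad \int_{B_r} |Ju|^2 e^{-2w} d\mu \le 1.
\end{equation}
Such a function is continuous, so by elliptic regularity it belongs to $W^{2,4}_{\mathrm{loc}} \subset C^1$.
Define
\begin{equation}
\label{kappaDefn}
\kappa_r(w) := e^{-2 w(0)} \sum_{i=1}^3 \sup_{u \in \cS_r(w)} |J_i u(0)|^2.
\end{equation}
Adding a constant to $w$ does not change $\kappa_r(w)$, and
\begin{equation}
\label{kappaComp}
\kappa_r(w) \le \exp\left(4 \norm{w - \tilde w}_{L^\infty(B_r)}\right) \kappa_r(\tilde w).
\end{equation}

When the weight is harmonic, the interior estimates do not depend on it at all.

\begin{lemma}[Uniform interior bounds]
\label{uniformLemma}
Let $\Phi = \phi + i \psi$ be holomorphic in $\D$ with $\Phi(0) = 0$, let $\tau \in \R$, and let $u \in \cS_r(\tau \phi)$.
Set
\begin{equation}
\label{vhkDefn}
v = e^{-\tau \Phi} u, \qquad h = e^{-\tau \Phi} D_+ u, \qquad k = e^{-\tau \overline{\Phi}} D_- u.
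\end{equation}
For every $s < r$, the $W^{1,4}(B_s)$ norms of $v$, $h$, and $k$ are at most $C(M, b, r, s)$.
In particular,
\begin{equation}
\label{kappaBound}
\kappa_r(\tau \phi) \le C_0(M, b, r).
\end{equation}
\end{lemma}

\begin{proof}
The normalization in \eqref{SDefn} reads
\begin{equation}
\label{vhkNorm}
\int_{B_r} \left( \rho^2 |v|^2 + |h|^2 + |k|^2 \right) dm \le 1.
\end{equation}
The operator $D_-$ commutes with multiplication by holomorphic functions, and $D_+$ commutes with multiplication by antiholomorphic functions.
Therefore,
\begin{equation}
\label{vEqns}
D_- v = e^{-2 i \tau \psi} k, \qquad D_+ v = h - \tau \Phi' v,
\end{equation}
while $D_- h = e^{-\tau\Phi} D_- D_+ u$ and $D_+ k = e^{-\tau \overline \Phi} D_+ D_- u$.
By \eqref{HbDefn} and \eqref{SDefn},
\begin{equation}
\label{hkEqns}
|D_- h| + |D_+ k| \le \tfrac 1 2 (M + |b|) \rho^2 |v|.
\end{equation}

For $2 \le q < \infty$ and $s < s'$, the Calder\'on--Zygmund inequality gives
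\begin{equation}
\label{CZ}
\norm{f}_{W^{1,q}(B_s)} \le C(q, s, s') \left( \norm{\bar\partial f}_{L^q(B_{s'})} + \norm{f}_{L^2(B_{s'})} \right),
\end{equation}
and the same holds with $\partial$ in place of $\bar \partial$.
As $\sigma$ is smooth on $\overline{B_r}$, we may apply this to $e^{\pm \sigma} f$ and so replace $\bar\partial$ by $D_-$ or $D_+$.
Choose $s < s_1 < s_2 < r$.
By \eqref{vhkNorm} and the first equation in \eqref{vEqns}, $v$ is bounded in $W^{1,2}(B_{s_2})$, hence in $L^4(B_{s_2})$.
Then \eqref{hkEqns} shows that $h$ and $k$ are bounded in $W^{1,4}(B_{s_1})$.
Returning to the first equation in \eqref{vEqns}, we find that $v$ is bounded in $W^{1,4}(B_s)$.
None of these bounds involves $\tau$ or $\Phi$.

Since $\Phi(0) = 0$ and $\rho(0) = 2$, we have
\begin{equation}
\label{Jat0}
Ju(0) = \left( v(0), \tfrac 1 2 h(0), \tfrac 1 2 k(0) \right),
\end{equation}
and \eqref{kappaBound} follows from the embedding $W^{1,4} \subset C^{0,1/2}$.
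\end{proof}

Next we define the spaces that appear as $\tau \to \infty$.
Let $Z \subset \D$ be locally finite and let $\alpha = (\alpha_p) \in \T^Z$.
For $0 < s \le 1$, let $\cM_s(Z, \alpha)$ be the space of pairs $(h,k) \in L^2(B_s, m; \C^2)$ such that
\begin{equation}
\label{MDefn}
D_- h = 0, \qquad D_+ k = 0, \qquad k(p) = \alpha_p h(p) \ \text{ for all } p \in Z \cap B_s.
\end{equation}
The first two conditions say that $e^{\sigma} h$ is holomorphic and $e^{-\sigma} k$ is antiholomorphic.
With both suprema taken over the unit ball of $\cM_s(Z, \alpha)$, set
\begin{equation}
\label{betaDefn}
\beta_s(Z, \alpha) := \tfrac 1 4 \sup |h(0)|^2 + \tfrac 1 4 \sup |k(0)|^2.
\end{equation}
This quantity is non-increasing in $s$, and it is bounded by a constant that depends only on $b$ and $s$.
Applying Montel's theorem and Fatou's lemma to extremal pairs shows that $\beta_s$ is upper semicontinuous in $\alpha$ and that
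\begin{equation}
\label{betaLimit}
\lim_{s \uparrow 1} \beta_s(Z, \alpha) = \beta_1(Z, \alpha).
\end{equation}

A saddle point of $\phi$ separates two valleys, and a function in $\cS_r(\tau\phi)$ is exponentially small in both.
The integral of its derivative from one valley to the other must therefore nearly vanish.
This produces the last condition in \eqref{MDefn}.

\begin{lemma}[Matching at saddle points]
\label{saddleLemma}
Let $\Phi = \phi + i\psi$ be holomorphic and non-constant in $\D$ with $\Phi(0) = 0$.
Assume that the zeros of $\Phi'$ are simple, denote their set by $Z$, and define
\begin{equation}
\label{alphaDefn}
\alpha_p(\tau) := e^{2 i \tau \psi(p)} \frac{|\Phi''(p)|}{\Phi''(p)}, \qquad p \in Z.
\end{equation}
If $\tau_j \to \infty$ and $\alpha_p(\tau_j) \to \alpha_p$ for every $p \in Z \cap B_r$, then
$$\limsup_{j \to \infty} \kappa_r(\tau_j \phi) \le \beta_r(Z, \alpha).$$
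\end{lemma}

\begin{proof}
Let $u_j \in \cS_r(\tau_j \phi)$ and define $v_j, h_j, k_j$ by \eqref{vhkDefn}.
By Lemma \ref{uniformLemma}, every subsequence has a further subsequence along which $(v_j, h_j, k_j)$ converges locally uniformly in $B_r$ to some $(v,h,k)$.
We claim that $v = 0$ and that $(h,k)$ lies in the unit ball of $\cM_r(Z, \alpha)$.
In view of \eqref{Jat0}, the lemma follows by applying the claim to nearly extremal functions for each of the three suprema in \eqref{kappaDefn}.

By \eqref{vEqns}, the functions $\tau_j \Phi' v_j = h_j - D_+ v_j$ are bounded in $L^4_{\mathrm{loc}}(B_r)$.
Thus $\Phi' v = 0$, and so $v = 0$.
Then \eqref{hkEqns} gives $D_- h = D_+ k = 0$, and \eqref{vhkNorm} shows that $(h,k)$ has norm at most $1$.

Fix $p \in Z \cap B_r$.
Since $\Phi''(p) \ne 0$, there is a conformal map $\zeta \mapsto z(\zeta)$, defined near $0$, with
$$z(0) = p, \qquad \Phi(z(\zeta)) = \Phi(p) + \zeta^2.$$
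Choose $y_0 > 0$ so small that the arc $y \mapsto z(iy)$, $|y| \le y_0$, is defined and lies in $B_r$.
Along this arc, $\Phi = \Phi(p) - y^2$ and
$$\frac{d}{dy} u_j(z(iy)) = i z' \partial u_j - i \overline{z'} \, \bar\partial u_j = i \left( z' D_+ u_j - \overline{z'} D_- u_j + c \, u_j \right),$$
where $c = 2 \operatorname{Re}(z' \partial \sigma)$ is bounded and independent of $j$.
We integrate over the arc, substitute \eqref{vhkDefn}, and divide by $\exp(\tau_j \overline{\Phi(p)})$.
This gives
\begin{equation}
\label{saddleIdentity}
\begin{aligned}
& i \int_{-y_0}^{y_0} e^{-\tau_j y^2} \left[ e^{2 i \tau_j \psi(p)} (z' h_j + c \, v_j) - \overline{z'} k_j \right] dy \\
&\qquad = e^{2 i \tau_j \psi(p)} e^{-\tau_j y_0^2} \left[ v_j(z(i y_0)) - v_j(z(-i y_0)) \right].
\end{aligned}
\end{equation}
Multiply \eqref{saddleIdentity} by $(\tau_j/\pi)^{1/2}$.
The right side tends to $0$.
On the left, $(\tau_j/\pi)^{1/2} e^{-\tau_j y^2}$ is an approximate identity, and $(v_j, h_j, k_j) \to (0, h, k)$ uniformly on the arc.
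Hence
$$e^{2 i \tau_j \psi(p)} z'(0) h(p) - \overline{z'(0)} \, k(p) \to 0.$$
Because $\Phi''(p) z'(0)^2 = 2$, we have $z'(0)/\overline{z'(0)} = |\Phi''(p)|/\Phi''(p)$.
It follows that $k(p) = \alpha_p h(p)$, which proves the claim.
\end{proof}

If the imaginary parts of the critical values are rationally independent, then averaging in $\tau$ makes the phases independent.

\begin{prop}[Averaged bound]
\label{averageProp}
Let $\Phi$ be as in Lemma \ref{saddleLemma}, and assume that the numbers $\psi(p)$, $p \in Z$, are linearly independent over $\mathbb{Q}$.
With $d\alpha$ denoting the Haar probability measure on $\T^Z$,
$$\limsup_{T \to \infty} \frac 1 T \int_T^{2T} \kappa_r(\tau \phi) \, d\tau \le \int_{\T^Z} \beta_r(Z, \alpha) \, d\alpha.$$
\end{prop}

\begin{proof}
The set $Z_r = Z \cap B_r$ is finite, and $\beta_r$ depends only on the phases indexed by $Z_r$.
Let $\pi_T$ be the law of
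$$\left( (\alpha_p(\tau))_{p \in Z_r}, \ \kappa_r(\tau\phi) \right) \in \T^{Z_r} \times [0, C_0]$$
when $\tau$ is uniformly distributed in $[T, 2T]$.
Choose $T_j \to \infty$ so that the upper limit is attained along $T_j$ and $\pi_{T_j}$ converges weakly to a measure $\pi_\infty$.
By the Kronecker--Weyl theorem, the first marginal of $\pi_\infty$ is Haar measure.
Each point $(\alpha, t)$ in the support of $\pi_\infty$ is a limit of points $(\alpha(\tau_j), \kappa_r(\tau_j\phi))$ with $\tau_j \to \infty$, so Lemma \ref{saddleLemma} gives $t \le \beta_r(Z, \alpha)$.
Integrating this inequality against $\pi_\infty$ completes the proof.
\end{proof}

\section{Stationary function spaces}
\label{S:Stationary}

We now define dimension per unit area and record two consequences of invariance.
After choosing the random weight, we bound the dimension of an eigenspace in terms of $\kappa_r$.
Finally, we bound the dimension of the limit space $\cM_1(Z, \alpha)$.

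By a {\em function space} we mean a closed subspace $\cE \subset L^2(\mu; \C^d)$ that consists of continuous functions and on which all point evaluations are bounded.
If $\set{e_n}$ is an orthonormal basis, the {\em Bergman function} of $\cE$ is
\begin{equation}
\label{KDefn}
K_{\cE}(z) := \sum_n |e_n(z)|^2 = \sum_{i=1}^d \sup\set{|f_i(z)|^2 : f \in \cE, \ \norm{f} \le 1}.
\end{equation}

Let $\omega$ be a random object, such as a potential or a marked point set, that can be pulled back by isometries.
Assume that $\omega$ is stationary, meaning that $\gamma^*\omega$ has the same law as $\omega$ for all $\gamma \in G$.
Suppose that we are given unitary operators $U_\gamma f = Q_\gamma \cdot (f \circ \gamma)$, where $Q_\gamma$ is a continuous function with values in the unitary matrices.
A measurable family of function spaces $\cE_\omega$ is {\em covariant} if $\cE_{\gamma^*\omega} = U_\gamma \cE_\omega$.
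In that case
$$\Dim \cE := \E \, K_{\cE_\omega}(z)$$
does not depend on $z$.
A measurable family of operators between two covariant families is covariant if $T_{\gamma^*\omega} U_\gamma = U_\gamma T_\omega$.
The families used below are measurable, since they are obtained from $\omega$ by the Borel functional calculus and by countably many Hilbert space operations.

The operators $U_\gamma$ that we need are the magnetic translations.
Let $\vartheta_\gamma$ be a continuous branch of $\arg \gamma'$, and for scalar functions set $U_\gamma u = e^{i b \vartheta_\gamma} \, u \circ \gamma$.
The identity $\sigma \circ \gamma = \sigma - b \log|\gamma'|$ gives
\begin{equation}
\label{covariance}
D_+ U_\gamma u = \gamma' \, U_\gamma D_+ u, \qquad D_- U_\gamma u = \overline{\gamma'} \, U_\gamma D_- u.
\end{equation}
Since $\rho = |\gamma'| \, \rho \circ \gamma$, the operator $U_\gamma$ commutes with $H_b$.
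Moreover, $J U_\gamma = U_\gamma J$ if on $\C^3$-valued functions we take
\begin{equation}
\label{QDefn}
Q_\gamma = \operatorname{diag}\left( e^{i b \vartheta_\gamma}, \ e^{i (b+1) \vartheta_\gamma}, \ e^{i (b-1) \vartheta_\gamma} \right).
\end{equation}

Both parts of the next lemma are well known, see \cite{BS01} and \cite{Ati76}.
We include the short proofs.

\begin{lemma}[Mass transport]
\label{transportLemma}
The following statements hold.
\begin{enumerate}
\item[(a)] If $\eta$ is a $\sigma$-finite Borel measure on $\D \times \D$ that is invariant under the diagonal action of $G$, then $\eta(B \times \D) = \eta(\D \times B)$ for $B = B_{1/2}$.
\item[(b)] If $\cE$ and $\cF$ are covariant families of function spaces and $T_\omega : \cE_\omega \to \cF_\omega$ is a covariant family of bounded bijections, then $\Dim \cE = \Dim \cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G$ is unimodular.
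Normalize its Haar measure so that $\int_G \one_B(\gamma z) \, d\gamma = 1$ for all $z$.
By Tonelli's theorem, the invariance of $\eta$, and the invariance of Haar measure under inversion,
$$\eta(B \times \D) = \int_G \eta(B \times \gamma^{-1} B) \, d\gamma = \int_G \eta(\gamma B \times B) \, d\gamma = \int_G \eta(\gamma^{-1} B \times B) \, d\gamma = \eta(\D \times B).$$

For (b), the operators $W = T (T^*T)^{-1/2} : \cE \to \cF$ are unitary and covariant.
With $\set{e_n}$ an orthonormal basis of $\cE$, the kernel of $W$ is the matrix $W(z, z') = \sum_n (W e_n)(z) \, e_n(z')^*$.
Its Hilbert--Schmidt norm satisfies
$$\int |W(0, z)|^2 d\mu(z) = K_{\cF}(0), \qquad \int |W(z, 0)|^2 d\mu(z) = K_{\cE}(0).$$
The function $\E |W(z, z')|^2$ is invariant under the diagonal action of $G$.
It is therefore symmetric, because a half-turn exchanges any two given points.
Taking expectations in the last display proves (b).
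\end{proof}

Let $a_1, a_2, \ldots$ be independent standard complex Gaussian variables.
For the rest of the article,
\begin{equation}
\label{PhiDefn}
\Phi(z) = \phi(z) + i \psi(z) := \sum_{n \ge 1} \frac{a_n}{\sqrt n} z^n, \qquad Z := \set{p \in \D : \Phi'(p) = 0}.
\end{equation}
Almost surely, the series converges locally uniformly in $\D$.
We define the pull-back by $\gamma^*\Phi = \Phi \circ \gamma - \Phi(\gamma(0))$.
The derivative $\Phi'$ is one of the hyperbolic Gaussian analytic functions of \cite[Chapter 2]{HKPV09}.

\begin{lemma}[Properties of the weight]
\label{GAFLemma}
With $\Phi$ and $Z$ as in \eqref{PhiDefn}, the following statements hold.
\begin{enumerate}
\item[(a)] $\Phi$ is stationary, and every bounded $G$-invariant measurable function of $\Phi$ is almost surely constant.
\item[(b)] Almost surely, the zeros of $\Phi'$ are simple.
For every Borel set $B$, we have $\E \, \#(Z \cap B) = \mu(B)/2\pi$.
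\item[(c)] Almost surely, the numbers $\psi(p)$, $p \in Z$, are linearly independent over $\mathbb{Q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The covariance of $\Phi'$ is $\E[\Phi'(z) \overline{\Phi'(\zeta)}] = (1 - z \bar \zeta)^{-2}$.
For $\gamma \in G$,
$$\gamma'(z) \overline{\gamma'(\zeta)} \left(1 - \gamma(z) \overline{\gamma(\zeta)}\right)^{-2} = (1 - z \bar\zeta)^{-2},$$
so $\gamma^*\Phi$ has the same law as $\Phi$.
If $|\gamma_n(0)| \to 1$, then $\gamma_n'(z) \to 0$ for each $z$, and
$$\E\left[(\gamma_n^*\Phi)'(z) \, \overline{\Phi'(\zeta)}\right] = \gamma_n'(z) \left(1 - \gamma_n(z) \bar\zeta\right)^{-2} \to 0.$$
Hence $\E[F(\Phi) F(\gamma_n^*\Phi)] \to (\E F)^2$ whenever $F$ is a bounded, continuous, real function of finitely many values of $\Phi'$.
By approximation in $L^2$, this extends to all bounded measurable $F$.
If $F$ is invariant, then its variance is zero, which proves (a).

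If $\Phi'$ has a multiple zero, then $-a_1$ is a critical value of $\Phi' - a_1$.
The latter function is independent of $a_1$ and has countably many critical values, so this event has probability zero.
By the Edelman--Kostlan formula \cite[Section 2.4]{HKPV09}, the zeros of a Gaussian analytic function $f$ have mean density $\frac 1 \pi \partial \bar\partial \log \E|f|^2$ with respect to $m$.
For $f = \Phi'$, this equals $\frac 2 \pi (1 - |z|^2)^{-2} = \rho^2/2\pi$, and (b) follows.

For (c), note first that $0 \notin Z$ almost surely.
Fix non-zero integers $c_1, \ldots, c_N$ and disjoint closed discs in $\D \setminus \set{0}$, $N$ in number, with rational centers and radii.
Condition on the $a_n$ with $n > N$.
Let $O$ be the set of $(a_1, \ldots, a_N) \in \C^N$ for which $\Phi'$ has exactly one zero $p_j$, counted with multiplicity, inside the $j$-th disc and no zero on its boundary.
Then $O$ is open, and each $p_j$ is holomorphic on $O$.
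So is $F = \sum_j c_j \Phi(p_j)$, and since $\Phi'(p_j) = 0$,
$$\frac{\partial F}{\partial a_n} = \frac 1 {\sqrt n} \sum_{j=1}^N c_j p_j^n, \qquad n = 1, \ldots, N.$$
The points $p_j$ are distinct and non-zero, so by the Vandermonde determinant these derivatives do not all vanish.
Thus $\operatorname{Im} F = \sum_j c_j \psi(p_j)$ has no critical point in $O$, and its zero set has Lebesgue measure zero.
There are countably many choices of integers and discs, which proves (c).
\end{proof}

The function $\phi$ is unbounded, and only its increments are stationary, so Lemma \ref{transportLemma}(b) does not apply to multiplication by $e^{-\tau\phi}$.
We get around this by folding $\phi$ into a bounded interval.

\begin{prop}[Inserting the weight]
\label{weightProp}
Let $V$ be a stationary potential with values in $\cV_M$, and let $\cE = \ker(H_b + V) \subset L^2(\mu)$.
For all $r \in (0,1)$ and $\tau > 0$,
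$$\Dim \cE \le \E \, \kappa_r(\tau\phi).$$
\end{prop}

\begin{proof}
For $u \in \cE$, the quadratic form of $H_b$ gives
$$2 \int_\D \left( |D_+ u|^2 + |D_- u|^2 \right) dm = \langle H_b u, u \rangle \le M \norm{u}^2.$$
Therefore $\norm{u}^2 \le \norm{Ju}^2 \le (1 + \frac M 2) \norm{u}^2$.
Together with interior regularity and \eqref{covariance}, this shows that $\cE$ and $J\cE$ are covariant families of function spaces.

Let $L > 0$ and let $s$ be uniformly distributed in $\R/2L\Z$, with $V$, $\Phi$, and $s$ independent.
Define
$$w(z) := \tau \dist(\phi(z) + s, \, 2L\Z).$$
For $\gamma \in G$, we have $\phi \circ \gamma + s = \operatorname{Re}(\gamma^*\Phi) + [s + \phi(\gamma(0))]$.
The bracket is uniformly distributed in $\R/2L\Z$ and independent of $(V, \Phi)$.
By Lemma \ref{GAFLemma}(a), the pair $(V, w)$ is stationary.
Since $0 \le w \le \tau L$, the space $\cF = e^{-w} J \cE$ is a covariant function space, and $e^{-w} J : \cE \to \cF$ is a covariant bounded bijection.
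If $u \in \cE$ and $\norm{e^{-w} Ju} \le 1$, then the restriction of $u$ to $B_r$ belongs to $\cS_r(w)$.
Lemma \ref{transportLemma}(b) and \eqref{KDefn} now give
\begin{equation}
\label{dimByKappa}
\Dim \cE = \Dim \cF = \E \, K_{\cF}(0) \le \E \, \kappa_r(w).
\end{equation}

Let $S = \sup_{B_r} |\phi|$.
As $S \le \sum_n |a_n| r^n$, all exponential moments of $S$ are finite.
If $\dist(s, L\Z) > S$, then on $B_r$ the function $w - w(0)$ equals $\tau\phi$ or $-\tau\phi$, according to whether $s \in (0, L)$ or $s \in (L, 2L)$.
Given $\Phi$, the remaining values of $s$ have probability at most $2S/L$.
For them we use $|w - w(0)| \le \tau S$ on $B_r$, which with \eqref{kappaComp} and \eqref{kappaBound} gives $\kappa_r(w) \le C_0 e^{4\tau S}$.
Substituting into \eqref{dimByKappa},
$$\Dim \cE \le \frac 1 2 \E \, \kappa_r(\tau\phi) + \frac 1 2 \E \, \kappa_r(-\tau\phi) + \frac{2 C_0}{L} \, \E\left[S e^{4 \tau S}\right].$$
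Since $\phi$ and $-\phi$ have the same law, letting $L \to \infty$ finishes the proof.
\end{proof}

It remains to count dimensions in the limit space.
We show that if this space is non-trivial, then each point of $Z$ removes one dimension.

\begin{prop}[Dimension of the limit space]
\label{countProp}
Given $\Phi$, let $\alpha_p$, $p \in Z$, be independent and uniformly distributed in $\T$.
Then
$$\E \, \beta_1(Z, \alpha) \le \frac{(2|b| - 1)_+}{4\pi}.$$
\end{prop}

\begin{proof}
Let $\cA$ be the space of all $(h,k) \in L^2(\D, m; \C^2)$ with $D_- h = D_+ k = 0$.
For $p \in Z$, define the bounded functional $\ell_p(h,k) = k(p) - \alpha_p h(p)$ on $\cA$, so that
$$\cM := \cM_1(Z, \alpha) = \bigcap_{p \in Z} \ker \ell_p.$$
We regard $\cA$ and $\cM$ as function spaces through the isometry $(h,k) \mapsto \rho^{-1}(h,k) \in L^2(\mu; \C^2)$, and all pointwise norms below refer to this identification.
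Then $K_{\cM}(0) = \beta_1(Z, \alpha)$.

Let $U_\gamma$ act through the last two entries of \eqref{QDefn}.
By \eqref{covariance}, $U_\gamma \cA = \cA$.
The family $\cM$ is covariant if we set $(\gamma^*\alpha)_p = e^{-2 i \vartheta_\gamma(p)} \alpha_{\gamma(p)}$ for $p \in \gamma^{-1} Z$.
These phases are again independent and uniform, so $(\Phi, \alpha)$ is stationary and $\E \, \beta_1(Z, \alpha) = \Dim \cM$.

The elements of $\cA$ are the square-integrable pairs $\left( (1 - |z|^2)^b f_1, (1 - |z|^2)^{-b} \overline{f_2} \right)$ with $f_1, f_2$ holomorphic.
The integral $\int_\D (1 - |z|^2)^{t} dm$ equals $\pi/(1+t)$ for $t > -1$ and is infinite otherwise.
Since the monomials are orthogonal on circles, the extremal functions at the origin are constant.
Hence, for all $z$,
\begin{equation}
\label{KA}
K_{\cA}(z) = K_{\cA}(0) = \frac{(1 + 2b)_+ + (1 - 2b)_+}{4\pi} = \frac 1 {2\pi} + \frac{(2|b| - 1)_+}{4\pi}.
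\end{equation}

Let $\Omega_0$ be the invariant event that $\cM \ne \set{0}$.
Let $Z_0$ be the set of $p \in Z$ such that $h(p) = k(p) = 0$ for all $(h,k) \in \cM$, and let $Z_1 = Z \setminus Z_0$.
We claim that, almost surely on $\Omega_0$, the following two statements hold.
\begin{enumerate}
\item[(i)] If $p \in Z_0$, then some $f \in \cA$ has $\ell_p(f) \ne 0$ and $\ell_q(f) = 0$ for all $q \in Z_0 \setminus \set{p}$.
\item[(ii)] If $p \in Z_1$, then some $f \in \cA$ has $\ell_p(f) \ne 0$ and $\ell_q(f) = 0$ for all $q \in Z \setminus \set{p}$.
\end{enumerate}

For (i), take a non-zero pair $(h,k) \in \cM$.
Both components vanish on $Z_0$.
If $h \not\equiv 0$, let $n \ge 1$ be the order of the zero of the holomorphic function $e^\sigma h$ at $p$, and take $f = (h/(z-p)^n, 0)$.
This pair belongs to $\cA$, vanishes on $Z_0 \setminus \set{p}$, and has $\ell_p(f) \ne 0$.
If $h \equiv 0$, take $f = (0, k/(\bar z - \bar p)^n)$, where $n$ is the order of the zero of $e^{-\sigma} k$ at $p$.

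For (ii), condition on $\Phi$ and fix $p \in Z$.
The space $\cM^{p} = \bigcap_{q \ne p} \ker \ell_q$ is independent of $\alpha_p$.
If it contains a pair with $(h(p), k(p)) \ne (0,0)$, then $\ell_p$ vanishes on $\cM^p$ for at most one value of $\alpha_p$, and this value has probability zero.
When $p \in Z_1$, such a pair exists in $\cM \subset \cM^p$.
As $Z$ is countable, (ii) follows.

Now attach independent uniform labels $t_p \in [0,1]$ to the points of $Z$, independently of $\alpha$.
Order $Z$ by placing $Z_0$ before $Z_1$ and using the labels within each class.
This gives a covariant total order $\prec$.
Set
$$\cA_p := \bigcap_{q \prec p} \ker \ell_q \subset \cA.$$
By (i) and (ii), almost surely on $\Omega_0$, the functional $\ell_p$ does not vanish on $\cA_p$ for any $p \in Z$.
Let $e_p \in \cA_p$ be a unit vector orthogonal to $\cA_p \cap \ker \ell_p$.
It is unique up to a constant phase, so $|e_p|$ is covariant.
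The space $\cA_p \cap \ker \ell_p$ contains $\cM$, and it contains $e_q$ whenever $p \prec q$.
Thus the $e_p$ are orthonormal and orthogonal to $\cM$.
By \eqref{KDefn}, for every $z$,
\begin{equation}
\label{Bessel}
K_{\cM}(z) + \one_{\Omega_0} \sum_{p \in Z} |e_p(z)|^2 \le \one_{\Omega_0} K_{\cA}(0).
\end{equation}

Consider the diagonally invariant measure
$$\eta(B' \times B'') := \E\Big[ \one_{\Omega_0} \sum_{p \in Z \cap B'} \int_{B''} |e_p|^2 d\mu \Big].$$
The conditional probability $\Prob(\Omega_0 \mid \Phi)$ is an invariant function of $\Phi$, so it is constant by Lemma \ref{GAFLemma}(a).
Lemma \ref{GAFLemma}(b) then gives $\eta(B' \times \D) = \Prob(\Omega_0) \mu(B')/2\pi$.
In particular, $\eta$ is $\sigma$-finite.
With $B = B_{1/2}$, Lemma \ref{transportLemma}(a) shows that
$$\E\Big[ \one_{\Omega_0} \int_B \sum_{p \in Z} |e_p|^2 d\mu \Big] = \eta(\D \times B) = \eta(B \times \D) = \Prob(\Omega_0) \frac{\mu(B)}{2\pi}.$$
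Averaging \eqref{Bessel} over $B$, taking expectations, and using \eqref{KA}, we arrive at
$$\Dim \cM \le \Prob(\Omega_0) \left( K_{\cA}(0) - \frac 1 {2\pi} \right) \le \frac{(2|b| - 1)_+}{4\pi},$$
as required.
\end{proof}

\section{Proofs of Main Theorems}
\label{S:Proofs}

We start with Theorem \ref{magnetic}, which combines the three propositions.

\begin{proof}[Proof of Theorem \ref{magnetic}]
Replacing $V$ by $V - E$, we may assume that $E = 0$ and that $V$ takes values in $\cV_M$.
By \eqref{nuDefn}, $\nu(\set{0}) = \Dim \ker(H_b + V)$.
Fix $r \in (0,1)$.
Averaging the inequality of Proposition \ref{weightProp} over $\tau$ gives
$$\nu(\set{0}) \le \E\left[ \frac 1 T \int_T^{2T} \kappa_r(\tau\phi) \, d\tau \right]$$
for every $T > 0$.
By Lemma \ref{GAFLemma}, $\Phi$ almost surely satisfies the hypotheses of Proposition \ref{averageProp}.
The bracket is at most $C_0$ by \eqref{kappaBound}, so the reverse Fatou lemma applies as $T \to \infty$ and yields
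$$\nu(\set{0}) \le \E \, \beta_r(Z, \alpha),$$
where the phases are independent and uniform.
Let $r \uparrow 1$.
By \eqref{betaLimit} and dominated convergence, the right side tends to $\E \, \beta_1(Z, \alpha)$.
Proposition \ref{countProp} then gives \eqref{atomBound}.

It remains to check equality when $|b| > \frac 1 2$, $V = 0$, and $E = |b|$.
The function $u = (1 - |z|^2)^{|b|}$ is annihilated by $D_-$ if $b > 0$ and by $D_+$ if $b < 0$.
By \eqref{HbDefn}, $H_b u = |b| u$.
Since $u(0) = 1$ and $\norm{u}^2 = 4\pi/(2|b| - 1)$, formula \eqref{KDefn} shows that $\nu(\set{|b|}) \ge (2|b|-1)/4\pi$.
\end{proof}

From now on, $b = 0$.
We pass to the uniform statements by way of the heat kernel.
Let $P_t(z, z')$ be the kernel of $e^{t\Delta}$ on $\D$.
For $V \in \cV_M$, the kernel of $e^{t(\Delta - V)}$ is given by the Dyson series
\begin{equation}
\label{Dyson}
P^V_t(z, z') = \sum_{n \ge 0} (-1)^n \int_{0 < s_1 < \cdots < s_n < t} \int_{\D^n} P_{s_1}(z, z_1) V(z_1) \cdots V(z_n) P_{t - s_n}(z_n, z') \, d\mu^{\otimes n} ds.
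\end{equation}
By the semigroup property, the $n$-th term has modulus at most $(tM)^n P_t(z,z')/n!$.
In particular, $|P_t^V| \le e^{tM} P_t$.
For a stationary potential, \eqref{nuDefn} gives
\begin{equation}
\label{Laplace}
\int e^{-tE} d\nu(E) = \E \, P_t^V(0,0).
\end{equation}

\begin{lemma}[Compactness]
\label{compactLemma}
Let $V_j$ be stationary potentials with values in $\cV_M$, and let $\nu_j$ be positive measures on $[-M, \infty)$ such that
\begin{equation}
\label{LaplaceClose}
\int e^{-tE} d\nu_j(E) - \E \, P_t^{V_j}(0,0) \to 0 \qquad \text{for every } t > 0.
\end{equation}
If $\eps_j \to 0$, then $\nu_j([-\eps_j, \eps_j]) \to 0$.
\end{lemma}

\begin{proof}
It suffices to show that every subsequence has a further subsequence with this property.
As $\cV_M$ is compact, we may assume that $V_j$ converges in law to some $V$.
Each $\gamma \in G$ acts on $\cV_M$ by a homeomorphism, so $V$ is stationary.
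Let $\nu$ be its density of states.

The $n$-th term of \eqref{Dyson} at $z = z' = 0$ is the integral of $V^{\otimes n}$ against a fixed function in $L^1(\mu^{\otimes n})$.
Finite sums of products are dense in that space, so this term is weak-$*$ continuous on $\cV_M$.
The series converges uniformly, and hence $V \mapsto P_t^V(0,0)$ is continuous.
By \eqref{Laplace} and \eqref{LaplaceClose}, the Laplace transforms of $\nu_j$ converge to that of $\nu$ for every $t > 0$.
The continuity theorem for Laplace transforms \cite[Section XIII.1]{Fel71} then gives $\nu_j(I) \to \nu(I)$ for every bounded interval $I$ whose endpoints are not atoms of $\nu$.
By Theorem \ref{magnetic}, $\nu$ has no atoms.
Thus, for every $\eps > 0$,
$$\limsup_{j \to \infty} \nu_j([-\eps_j, \eps_j]) \le \nu([-\eps, \eps]),$$
and the right side tends to $0$ with $\eps$.
\end{proof}

The uniform continuity of the density of states is now immediate.

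\begin{proof}[Proof of Theorem \ref{DOS}]
The absence of atoms is the case $b = 0$ of Theorem \ref{magnetic}.
For the uniform bound, we may assume that $E = 0$.
If it failed, there would be stationary potentials $V_j$ with values in $\cV_M$ whose densities of states satisfy $\nu_j([-\frac 1 j, \frac 1 j]) > \delta$.
By \eqref{Laplace}, this contradicts Lemma \ref{compactLemma}.
\end{proof}

For closed surfaces, we view the lifted potential from a random base point.

\begin{proof}[Proof of Theorem \ref{clusterI}]
Suppose that the theorem fails for some $M, \iota, \delta$.
Then there are hyperbolic surfaces $X_j = \Gamma_j \backslash \D$ of genus $g_j$ that satisfy \eqref{injCond} with $\eps = \frac 1 j$ and $R = j$, and $\Gamma_j$-invariant functions $W_j \in \cV_M$, such that $-\Delta_{X_j} + W_j$ has more than $\delta g_j$ eigenvalues in $[-\frac 1 j, \frac 1 j]$.
Let $\nu_j$ be the eigenvalue counting measure of this operator divided by $\area(X_j) = 4\pi(g_j - 1)$.
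Then
\begin{equation}
\label{contra}
\nu_j([-\tfrac 1 j, \tfrac 1 j]) \ge \frac{\delta}{4\pi}.
\end{equation}

Let $V_j = W_j \circ \gamma$, where $\Gamma_j \gamma$ is distributed according to the $G$-invariant probability measure on $\Gamma_j \backslash G$.
This is a stationary potential.
The heat kernel on $X_j$ is the sum of the $\Gamma_j$-translates of $P_t^{W_j}$.
Therefore, with $F_j$ a fundamental domain for $\Gamma_j$,
\begin{equation}
\label{traceError}
\left| \int e^{-tE} d\nu_j(E) - \E \, P_t^{V_j}(0,0) \right| \le \frac{e^{tM}}{\mu(F_j)} \int_{F_j} \sum_{\gamma \in \Gamma_j \setminus \set{1}} P_t(z, \gamma z) \, d\mu(z).
\end{equation}
Writing $d$ for the hyperbolic distance, we have $P_t(z, z') \le C(t) e^{-d(z,z')^2/8t}$, see \cite[Section 7.4]{Bus92}.
The balls of radius $\iota$ about the points $\gamma z$ are disjoint, so at most $C(\iota) e^n$ of these points lie within distance $n$ of $z$.
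Also, $d(z, \gamma z) \ge 2 \inj(z)$ for $\gamma \ne 1$.
The sum in \eqref{traceError} is thus at most
$$C(t, \iota) \sum_{n \ge \lfloor 2 \inj(z) \rfloor} e^{n - n^2/8t}.$$
This is bounded uniformly in $z$ and $j$, and it tends to $0$ uniformly on the set where $\inj(z) \ge j$.
The rest of $F_j$ has relative area at most $\frac 1 j$.
Hence \eqref{LaplaceClose} holds, and Lemma \ref{compactLemma} contradicts \eqref{contra}.
\end{proof}

Lastly, uniformization turns variable curvature into a bounded potential.

\begin{proof}[Proof of Theorem \ref{clusterII}]
By the Gauss--Bonnet theorem, $g \ge 2$.
The metric of $X$ is therefore a smooth positive multiple $f$ of a hyperbolic metric, whose associated objects we mark with a subscript $0$.
The Gauss curvature $\mathsf K$ of $X$ satisfies
$$f \mathsf K = -1 - \tfrac 1 2 \Delta_0 \log f.$$
Evaluating at a maximum and at a minimum of $f$ shows that $A^{-1} \le f \le A$.

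Let $\eps_0, R_0$ be given by Theorem \ref{clusterI} for the parameters $A\Lambda$, $A^{-1/2}\iota$, and $\delta$.
Set $\eps = A^{-2} \eps_0$ and $R = A^{1/2} R_0$.
In negative curvature, $\inj(x)$ is half the length of the shortest non-contractible loop through $x$.
Thus $\inj_0 \ge A^{-1/2} \inj$, and
$$\area_0\set{\inj_0 < R_0} \le A \area\set{\inj < R} \le A \eps \area(X) \le \eps_0 \area_0(X).$$
By Theorem \ref{clusterI}, the operator $-\Delta_0 - \lambda f$ has at most $\delta g$ eigenvalues in $[-\eps_0, \eps_0]$.

Let $Y$ be the span of the eigenfunctions of $-\Delta_X$ with eigenvalues in $[\lambda - \eps, \lambda + \eps]$.
Since $-\Delta_0 - \lambda f = f(-\Delta_X - \lambda)$, every $u \in Y$ satisfies
$$\norm{(-\Delta_0 - \lambda f) u}_{0} \le A^{1/2} \norm{(-\Delta_X - \lambda) u}_{L^2(X)} \le A^{1/2} \eps \norm{u}_{L^2(X)} \le \eps_0 \norm{u}_{0},$$
where $\norm{\cdot}_0$ is the hyperbolic $L^2$ norm.
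It follows that the spectral projection of $-\Delta_0 - \lambda f$ onto $[-\eps_0, \eps_0]$ is injective on $Y$.
Hence $\dim Y \le \delta g$.
\end{proof}

\end{document}
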